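\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Dc}{\mathsf{D}^{\mathrm{c}}}
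\newcommand{\Lo}{\otimes^{\mathbb{L}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\fd}{fd}

\title{The Derived Auslander--Iyama Correspondence for subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Over a perfect field, Jasso and Muro classified the Hom-finite algebraic
  triangulated categories with a $d\ZZ$-cluster tilting object by means of
  twisted periodic algebras, and proved that they have unique enhancements. We
  extend both statements to $d\ZZ$-cluster tilting subcategories that are
  locally of finite type, and show that this condition is equivalent to twisted
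  periodicity. We also obtain a correspondence over an arbitrary field. The
  extension to all subcategories is false: over every field we construct a
  triangulated category with a full exceptional collection and two inequivalent
  smooth and proper enhancements, and for every $d$ we construct Hom-finite
  $d\ZZ$-cluster tilting subcategories that are not twisted periodic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\kk$ be a field and $d\geq1$ an integer. The Derived Auslander--Iyama
Correspondence of Jasso and Muro \cite[Thm.~A]{JM}, whose case $d=1$ is due to
Muro \cite{Mur22}, concerns Hom-finite algebraic triangulated categories $\T$
with split idempotents and a basic $d\ZZ$-cluster tilting \emph{object} $c$. If
$\kk$ is perfect, it says that $\T$ has a unique enhancement, and that the pairs
$(\T,c)$ are classified by the twisted $(d+2)$-periodic algebra $\T(c,c)$
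together with the bimodule $\T(c,c[-d])$. In this article we determine the
$d\ZZ$-cluster tilting \emph{subcategories} to which this classification
extends. The answer involves two notions.

\begin{definition*}
  Let $\C$ be a Hom-finite additive category with split idempotents.
  \begin{enumerate}
  \item We call $\C$ \emph{locally of finite type} if for each $x\in\C$ there is
    an $x'\in\C$ such that every morphism in $\add(x)$ has a weak kernel in $\C$
    whose source lies in $\add(x')$.
  \item Let $I$ be an invertible $\C$-bimodule. We call $(\C,I)$ \emph{twisted
      $(d+2)$-periodic} if there is an exact sequence of $\C$-bimodules
    \begin{equation}\label{eq:periodic}
      0\to I\to F_{d+1}\to\cdots\to F_1\to F_0\to\C\to0
    \end{equation}
    in which every $F_i$ is a flat bimodule.
  \end{enumerate}
\end{definition*}

A Hom-finite triangulated category satisfies the first condition if, for each
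$x$, the cones of the morphisms in $\add(x)$ involve only finitely many
indecomposable objects. The second condition is the usual one when $\C$ has an
additive generator.

\begin{thmintro}\label{thm:A}
  Let $\kk$ be perfect. The following sets are in bijection:
  \begin{enumerate}
  \item Quasi-equivalence classes of small DG categories $\A$ such that
    \begin{enumerate}
    \item $H^0(\A)$ is Hom-finite and additive, with split idempotents,
    \item $H^0(\A)$ is a $d\ZZ$-cluster tilting subcategory of $\Dc(\A)$, and
    \item $H^0(\A)$ is locally of finite type.
    \end{enumerate}
  \item Equivalence classes of pairs $(\T,\C)$, where $\T$ is a Hom-finite
    algebraic triangulated category with split idempotents and $\C\subseteq\T$
    is a $d\ZZ$-cluster tilting subcategory that is locally of finite type.
  \item Equivalence classes of twisted $(d+2)$-periodic pairs $(\C,I)$.
  \end{enumerate}
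  The bijections send $\A$ to $(\Dc(\A),H^0(\A))$ and $(\T,\C)$ to
  $(\C,\C(-,-[-d]))$. Every $\T$ as in (2) has a unique DG enhancement.
\end{thmintro}

An equivalence of pairs is an equivalence of triangulated categories that
matches the subcategories in (2), and an equivalence of categories that matches
the bimodules up to isomorphism in (3). For $\C=\add(c)$ the condition of being
locally of finite type is automatic, and Theorem~\ref{thm:A} is
\cite[Thm.~A]{JM}. Jasso and Muro point out that their proof does not cover even
locally finite categories \cite[Sec.~4.7]{JM}.

No finiteness condition beyond Hom-finiteness appears in (3). Indeed, twisted
periodicity implies that $\C$ is locally of finite type
(Proposition~\ref{prop:periodic-lft}). Thus, over a perfect field, \emph{a
  $d\ZZ$-cluster tilting subcategory of a Hom-finite algebraic triangulated
  category with split idempotents is twisted $(d+2)$-periodic if and only if it
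  is locally of finite type}, and the class in (2) cannot be enlarged.

Over an imperfect field the correspondence fails as stated
\cite[Sec.~5.5]{JM}. Our second result identifies what the twisted periodic
pairs classify in general. We say that $R=\tau^{\leq0}\A$ is \emph{weakly
  smooth} if the complex of $H^0(\A)$-bimodules $H^0(\A)\Lo_RH^0(\A)$ has flat
dimension at most $d+1$.

\begin{thmintro}\label{thm:B}
  Let $\kk$ be any field. The map $\A\mapsto(H^0(\A),H^{-d}(\A))$ is a bijection
  from the quasi-equivalence classes of DG categories that satisfy (1a) and (1b)
  and have $\tau^{\leq0}\A$ weakly smooth, to the equivalence classes of twisted
  $(d+2)$-periodic pairs. It restricts to a bijection between:
  \begin{enumerate}
  \item Quasi-isomorphism classes of DG algebras $A$ such that $H^0(A)$ is basic
    and finite-dimensional, $A\in\Dc(A)$ is $d\ZZ$-cluster tilting, and
    $\tau^{\leq0}A$ is homologically smooth.
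  \item Equivalence classes of pairs $(\Lambda,I)$, where $\Lambda$ is a basic
    Frobenius algebra and $I$ is an invertible bimodule that is stably
    isomorphic to $\Omega^{d+2}_{\Lambda^e}(\Lambda)$.
  \end{enumerate}
  If $\kk$ is perfect, then the smoothness condition in (1) is automatic.
\end{thmintro}

One might hope that the uniqueness of enhancements, at least, holds for all
Hom-finite $d\ZZ$-cluster tilting subcategories. Every triangulated category is
$1\ZZ$-cluster tilting in itself, so the next result refutes this.

\begin{thmintro}\label{thm:C}
  Over every field there is a triangulated category with a full exceptional
  collection of length $10$ that has two smooth and proper DG enhancements which
  are not quasi-equivalent.
\end{thmintro}

Non-unique enhancements over a field appear in \cite{Kaj13,RVdB19,RSVdB26}. The
examples in the last two articles come from transcendental field extensions and
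are not Hom-finite.

For $d\geq2$ the objects of $\C$ are rigid, and one might expect the finiteness
condition to be automatic. This is not so.

\begin{thmintro}\label{thm:D}
  Let $\kk$ be countable, for example $\kk=\overline{\mathbb{Q}}$. For every
  $d\geq1$ there is a Hom-finite algebraic triangulated category with split
  idempotents that has a $d\ZZ$-cluster tilting subcategory $\C$ such that
  $(\C,I)$ is not twisted $(d+2)$-periodic for any $I$.
\end{thmintro}

We do not know whether Theorem~\ref{thm:C} has an analogue for $d\geq2$, nor
whether Theorem~\ref{thm:D} holds for $d\geq2$ over uncountable fields. The word
`algebraic' cannot be dropped from Theorem~\ref{thm:A}, already for categories
with finitely many indecomposables \cite{DM26,HL26}.

\subsection*{Applications}

Over a perfect field, every Hom-finite algebraic triangulated category that is
locally finite in the sense of \cite{Ami07,Kra12} has a unique enhancement. So
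do cluster tubes, which are not locally finite. If $\C$ has no semisimple block,
then the pair $(\T,\C)$ in Theorem~\ref{thm:A} is determined by the additive
category $\C$ alone. See Section~\ref{sec:recognition}.

\subsection*{Outline of the proofs and structure of the article}

We do not use the main theorem of \cite{JM} or the $A_\infty$-obstruction theory
behind it. We study instead the connective cover $R=\tau^{\leq0}\A$ through the
complex $K(R)=\C\Lo_R\C$, where $\C=H^0(\A)$. This complex plays the part of the
cellular chains of a universal cover. It has only two homology bimodules, $\C$
and $I$, and a bound on its flat dimension yields a
sequence~\eqref{eq:periodic}. The same bound kills all obstructions to mapping
out of $R$, which gives uniqueness. Conversely, every
sequence~\eqref{eq:periodic} is realised by attaching cells. These arguments
occupy Section~\ref{sec:connective}. They are modelled on the classical ones for
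CW complexes \cite{Wal65}; see \cite{DS07} for Postnikov invariants of DG
algebras.

The cluster tilting property only says that $K(R)$ has flat dimension at most
$d+1$ when tested against tensor products of one-sided modules. In
Section~\ref{sec:periodic} we show that such tests suffice when $\C$ is locally
of finite type. For finite-dimensional algebras this principle is due to
Auslander and Reiten \cite{AR91}, and it underlies \cite{GSS03,Han20,JM}.

In Section~\ref{sec:enhancements} we return from $R$ to $\A$ and prove
Theorems~\ref{thm:A} and~\ref{thm:B}. Tomonaga \cite{Tom26} has shown that the
connective cover of any $d$-cluster tilting subcategory determines the ambient
DG category, and has characterised such covers homologically.
Propositions~\ref{prop:laurent} and~\ref{prop:ct} are periodic variants of these
results, for which we give direct proofs. Theorems~\ref{thm:C} and~\ref{thm:D}
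are proved in Section~\ref{sec:counter}.

\subsection*{Conventions}

Categories are essentially small, and categories and functors are $\kk$-linear.
We write $V^\vee$ for the dual of a vector space. Right modules are
contravariant functors, and a bimodule $M(x,y)$ is contravariant in $x$. A
bimodule is \emph{finite-valued} if all $M(x,y)$ are finite-dimensional. An
invertible bimodule is one isomorphic to $\C(-,\sigma-)$ for an autoequivalence
$\sigma$. We put $X_i=X^{-i}$ and $H_i=H^{-i}$, and call $X$
\emph{$n$-connective} if $H_i(X)=0$ for $i<n$. We write $\fib(f)=\cone(f)[-1]$,
and $\Dc(\A)$ for the perfect derived category. A triangulated category has a
unique enhancement if any two of its pre-triangulated DG enhancements are
quasi-equivalent.

\section{Twisted periodic categories}\label{sec:periodic}

\begin{setting}
  In Sections~\ref{sec:periodic}--\ref{sec:enhancements}, $\C$ is a small
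  Hom-finite additive category with split idempotents.
\end{setting}

\subsection{Flat dimension and blocks}

A $0$-connective complex of bimodules $K$ has \emph{flat dimension at most $n$}
if $H_i(K\Lo_{\C^e}X)=0$ for all $i>n$ and all bimodules $X$. It suffices to
consider finitely presented $X$. If $K$ consists of free bimodules $K_i$,
$i\geq0$, then the condition means that $H_i(K)=0$ for $i>n$ and that
$\coker(K_{n+1}\to K_n)$ is flat. If $N$ is finite-valued, then
$N=N^{\vee\vee}$, and therefore
\begin{equation}\label{eq:duality}
  \Hom_{\D(\C^e)}(K,N[i])\cong H_i(K\Lo_{\C^e}N^\vee)^\vee .
\end{equation}
In particular, $\Ext^1_{\C^e}(F,N)=0$ for every flat bimodule $F$.

The \emph{blocks} $\C_b$ of $\C$ are spanned by the classes of indecomposable
objects that are linked by zig-zags of non-zero morphisms. We call a block
\emph{semisimple} if all its endomorphism algebras are semisimple.

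\begin{lemma}\label{lem:local}
  The centre of a block is a local ring.
\end{lemma}
\begin{proof}
  Let $z$ be central. For $x$ indecomposable, $z_x$ is invertible or nilpotent.
  If there is a non-zero morphism between indecomposable objects $x$ and $y$,
  then the same alternative holds for $z_x$ and $z_y$. Hence $z$ or $1-z$ is
  invertible.
\end{proof}

\subsection{Categories that are locally of finite type}

\begin{proposition}\label{prop:periodic-lft}
  If $(\C,I)$ is twisted $(d+2)$-periodic, then $\C$ and $\C^\op$ are locally of
  finite type, and every finitely presented module embeds in a representable
  one.
\end{proposition}
\begin{proof}
  The hypothesis is left-right symmetric. On either side, \eqref{eq:periodic} is
  a bounded exact complex of flat modules, so it stays exact when tensored with
  a module. Put $F=I^{-1}\otimes_\C F_{d+1}$. Then $F$ is a flat bimodule, and
  we have a morphism $\iota\colon\C\to F$ such that $N\to F\otimes_\C N$ is
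  injective for every left module $N$.

  Fix $x\in\C$ and let $\Gamma=\C(x,x)$. The element $\iota(1_x)\in F(x,x)$
  commutes with $\Gamma$. By Lazard's theorem, $F$ is a filtered colimit of
  finite sums $P=\bigoplus_i\C(b_i,-)\otimes_\kk\C(-,a_i)$. Since $\Gamma$ is
  finite-dimensional, $\iota(1_x)$ lifts to an element of some $P(x,x)$ that
  commutes with $\Gamma$. Put $x'=\bigoplus_ib_i$ for this $P$.

  Let $f\colon x_1\to x_0$ be a morphism in $\add(x)$ and $N=\coker\C(f,-)$.
  Then $N=\C(x,-)\otimes_\Gamma N(x)$, and the injection $N\to F\otimes_\C N$
  factors through
  \[
    P(x,-)\otimes_\Gamma N(x)\cong\C(w,-),\qquad w\in\add(x').
  \]
  Thus $N$ embeds in $\C(w,-)$. Equivalently, $f$ is a weak cokernel of a
  morphism $g\colon w\to x_1$.

  We finish as for rings whose injective modules are flat \cite{Col75}. By the
  symmetric argument, $g$ is a weak kernel of some morphism $f'$. As $f'g=0$,
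  the morphism $f'$ factors through $f$. If $fa=0$, then $f'a=0$, so $a$ factors
  through $g$. Hence $g$ is a weak kernel of $f$.
\end{proof}

In particular, if $\C$ is the category of finitely generated projective modules
over a finite-dimensional algebra $\Lambda$, then twisted periodicity forces
$\Lambda$ to be self-injective. Flat $\Lambda$-bimodules are projective. Thus
$(\C,I)$ is twisted $(d+2)$-periodic precisely when $\Lambda$ is self-injective
and $I$ is stably isomorphic to $\Omega_{\Lambda^e}^{d+2}(\Lambda)$.

\begin{lemma}\label{lem:finite-add}
  Let $\C$ be locally of finite type, let $x$ and $x'$ be as in the definition,
  and put $\Gamma=\C(x,x)$. For every $y\in\C$, the left $\Gamma$-module
  $\C(y,x)$ lies in $\add(\C(x',x))$.
\end{lemma}
\begin{proof}
  Choose $a\colon y\to x_1$ and $f\colon x_1\to x_0$, with $x_i\in\add(x)$, that
  induce a projective presentation $\C(x_0,x)\to\C(x_1,x)\to\C(y,x)\to0$. Then
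  $fa=0$. Let $g\colon w\to x_1$ be a weak kernel of $f$ with $w\in\add(x')$,
  and write $a=gb$. Since $fg=0$, the map $\C(g,x)$ induces a map
  $\C(y,x)\to\C(w,x)$, of which $\C(b,x)$ is a retraction.
\end{proof}

\begin{proposition}\label{prop:filtration}
  Let $\kk$ be perfect and $\C$ locally of finite type. Every finitely presented
  bimodule $X$ has a finite filtration whose subquotients are direct summands of
  bimodules $N\otimes_\kk M$, with $N$ a left module and $M$ a right module.
\end{proposition}
\begin{proof}
  Choose $x$ such that a presentation of $X$ only involves objects of $\add(x)$.
  With $\Gamma=\C(x,x)$ we have $X(y,z)=X(x,z)\otimes_\Gamma\C(y,x)$. Let
  $U=\C(x',x)$ and $E=\End_\Gamma(U)^\op$, and put
  \[
    N(z)=X(x,z)\otimes_\Gamma U,\qquad M(y)=\Hom_\Gamma(U,\C(y,x)).
  \]
  By Lemma~\ref{lem:finite-add}, $M(y)$ is a projective left $E$-module and
  $U\otimes_EM(y)\cong\C(y,x)$. Hence $X\cong N\otimes_EM$. Let $\mathfrak{r}$
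  be the radical of the finite-dimensional algebra $E$. As $M$ has projective
  values, the submodules $N\mathfrak{r}^i$ induce a finite filtration of $X$
  with subquotients
  \[
    (N\mathfrak{r}^i/N\mathfrak{r}^{i+1})\otimes_{E/\mathfrak{r}}(M/\mathfrak{r}M).
  \]
  The algebra $E/\mathfrak{r}$ is separable, so each of these is a direct
  summand of the corresponding tensor product over $\kk$.
\end{proof}

\section{Connective DG categories}\label{sec:connective}

\begin{setting}
  In this section, a \emph{connective DG category} $R$ has the same objects as
  $\C$, satisfies $R_i=0$ for $i<0$, and comes with an identification
  $H_0(R)=\C$. Morphisms are DG functors that induce the identity of $\C$. We
  write $r\mapsto\bar r$ for the projection $R\to\C$, and put $K(R)=\C\Lo_R\C$.
\end{setting}

We use Nakayama's Lemma in the following form. A DG $R$-module $P$ with
$H_i(P)=0$ for $i\ll0$ is $n$-connective if and only if $P\Lo_R\C$ is, and in
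that case they have the same $H_n$.

\subsection{The Hurewicz map}

We call $R$ \emph{quasi-free} if its underlying graded category is free on a
graded linear quiver $V$. Every $R$ has a quasi-free resolution. For $m\geq1$,
let $\sk_mR$ be the DG subcategory generated by $V_0,\dots,V_m$. In this section
unadorned tensor products are taken over the discrete linear category on the
objects of $\C$. The standard bimodule resolution
$0\to R\otimes V\otimes R\to R\otimes R\to R\to0$ shows that $K(R)$ is the
complex of free bimodules
\[
  K_0=\C\otimes\C,\qquad K_{i+1}=\C\otimes V_i\otimes\C\quad(i\geq0).
\]
To describe its differential, define $\delta\colon R_i\to K_{i+1}$ by
\[
  \delta(v_1\cdots v_n)=\sum_j\overline{v_1\cdots v_{j-1}}\otimes v_j\otimes
  \overline{v_{j+1}\cdots v_n}.
\]
Then $\partial(1\otimes v\otimes1)$ is $\delta(\partial v)$ if $v$ has positive
degree, and $\bar v\otimes1-1\otimes\bar v$ if $v\in V_0$. The map $\delta$ is
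natural in $R$ and kills all words with two letters of positive degree.

\begin{lemma}\label{lem:hurewicz}
  Let $f\colon R\to R'$ be a morphism of quasi-free connective DG categories
  whose cone is $(m+1)$-connective, where $m\geq1$. Then $\cone K(f)$ is
  $(m+2)$-connective, and the natural map
  \[
    \delta\colon H_i(\cone f)\longrightarrow H_{i+1}(\cone K(f))
  \]
  is an isomorphism of bimodules for $i=m+1$ and is surjective for $i=m+2$.
\end{lemma}
\begin{proof}
  We can factor $f$ as the adjunction of free generators $W$ of degrees at least
  $m+1$ followed by a quasi-isomorphism, and so assume that $f$ is such an
  adjunction. Then $\delta$ induces a surjection of complexes
  $R'/R\to\C\otimes W\otimes\C$, whose target is a shift of $K(R')/K(R)$. Its
  kernel vanishes below degree $m+1$. In degree $m+1$ the kernel is spanned by
  the elements $(\partial a)wb$ and $bw(\partial a)$ with $a\in R_1$, $b\in R_0$
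  and $w\in W_{m+1}$. As $\partial w\in R$, these are, up to sign, the
  boundaries in $R'/R$ of $awb$ and $bwa$, which lie in the kernel. So the
  kernel is $(m+2)$-connective, and the lemma follows.
\end{proof}

Any quasi-free $R$ maps to a quasi-free resolution $Q$ of $\C$, and
$K(Q)\simeq\C$. Applying the lemma to this map gives the following.

\begin{corollary}\label{cor:hurewicz}
  If $R$ is quasi-free and $H_i(R)=0$ for $0<i<d$, then $H_iK(R)=0$ for
  $0<i\leq d$, and $\delta\colon H_d(R)\to H_{d+1}K(R)$ is an isomorphism.
\end{corollary}

\subsection{Polynomial DG categories}

\begin{definition}
  Let $I$ be an invertible bimodule. A connective DG category $R$ is
  \emph{polynomial of type $I$} if $H_*(R)$ is the tensor category of $I$ over
  $\C$, with $I$ in homological degree $d$. It is \emph{weakly smooth} if,
  moreover, $K(R)$ has flat dimension at most $d+1$.
\end{definition}

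When $H_d(R)=I=\C(-,\sigma-)$, we choose cycles $u_y\in R_d(\sigma y,y)$ that
represent the identities of the objects $\sigma y$.

\begin{lemma}\label{lem:polynomial}
  Suppose that $H_i(R)=0$ for $0<i<d$ and that $H_d(R)=I$ is invertible.
  \begin{enumerate}
  \item $R$ is polynomial if and only if $H_iK(R)=0$ for all $i>d+1$.
  \item Let $m>d$. If $H_i(R)=0$ for $i\geq m$ and $H_iK(R)=0$ for $d+1<i<m+2$,
    then $H_{m+2}K(R)(-,y)\cong H_{m-d}R(-,\sigma y)$ for all $y$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $J=\ker(R\to\C)$, and let $W_y$ be the cone of
  $u_y\colon R(-,\sigma y)[d]\to J(-,y)$. Then $R$ is polynomial if and only if
  all $W_y$ are acyclic. The triangle $J\Lo_R\C\to\C\to K(R)$ shows that
  $H_i(J\Lo_R\C)=H_{i+1}K(R)$ for $i\geq0$. The map $u_y\Lo_R\C$ has source
  $\C(-,\sigma y)[d]$ and $d$-connective target, and it is bijective on $H_d$.
  Hence $H_i(W_y\Lo_R\C)$ is zero for $i\leq d$ and is $H_{i+1}K(R)(-,y)$ for
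  $i>d$. Nakayama's Lemma now gives (1). In (2) it gives
  $H_{m+1}(W_y)\cong H_{m+2}K(R)(-,y)$, and this module is
  $H_{m-d}R(-,\sigma y)$ because $H_m(J)=H_{m+1}(J)=0$.
\end{proof}

Thus a polynomial $R$ of type $I$ determines a triangle in $\D(\C^e)$
\begin{equation}\label{eq:eta}
  I[d+1]\longrightarrow K(R)\longrightarrow\C\xrightarrow{\ \eta_R\ }I[d+2].
\end{equation}
If $R$ is weakly smooth, then the exact sequence
\[
  0\to I\to\coker(K_{d+2}\to K_{d+1})\to K_d\to\cdots\to K_0\to\C\to0
\]
shows that $(\C,I)$ is twisted $(d+2)$-periodic.

\subsection{Existence}

\begin{theorem}\label{thm:existence}
  If $(\C,I)$ is twisted $(d+2)$-periodic, then there is a weakly smooth
  polynomial DG category of type $I$.
\end{theorem}

We add one homology bimodule at a time, using the next lemma.

\begin{lemma}\label{lem:step}
  Let $m\geq1$ and let $R$ be quasi-free with $H_i(R)=0$ for $i\geq m$. Let
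  $\theta$ be a surjection from $Y=\coker(K(R)_{m+3}\to K(R)_{m+2})$ to a
  bimodule $N$, and view it also as a morphism $K(R)\to N[m+2]$. There is a
  quasi-free $R'$ with
  \[
    \sk_mR'=\sk_mR,\qquad H_m(R')\cong N,\qquad H_i(R')=0\quad(i>m),
  \]
  and a morphism $K(R')\to\fib(\theta)$ in $\D(\C^e)$ that is bijective on $H_i$
  for $i\leq m+2$.
\end{lemma}
\begin{proof}
  Let $S=\sk_mR$. By Lemma~\ref{lem:hurewicz},
  \[
    H_m(S)\cong H_{m+1}(R/S)\cong H_{m+2}(K(R)/K(S))=Y.
  \]
  Construct $R'$ from $S$ by adjoining generators of degree $m+1$ that kill
  $\ker\theta\subseteq H_m(S)$, and then generators of higher degrees that kill
  all homology above degree $m$. The inclusion $S\to R$ extends to
  $f\colon R'\to R$, because $H_i(R)=0$ for $i\geq m$. The only homology of
  $\cone f$ is $N$, in degree $m+1$.

  By Lemma~\ref{lem:hurewicz}, $Z=\cone K(f)$ is $(m+2)$-connective, with
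  $H_{m+2}(Z)\cong N$ and $H_{m+3}(Z)=0$. By naturality, $K(R)/K(S)\to Z$
  induces $\theta$ on $H_{m+2}$. So the composite $K(R)\to Z\to N[m+2]$ is
  $\theta$. The cone of the induced morphism $K(R')\to\fib(\theta)$ is the fibre
  of $Z\to N[m+2]$, which is $(m+4)$-connective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
  Let $F$ be the complex $F_{d+1}\to\cdots\to F_0$ from~\eqref{eq:periodic}. It
  has flat dimension at most $d+1$, and it is the fibre of a morphism
  $\eta\colon\C\to I[d+2]$. For $m>d$ we construct quasi-free DG categories
  $R^{(m)}$ such that:
  \begin{itemize}
  \item $H_i(R^{(m)})$ is finite-valued, vanishes for $0<i<d$ and for $i\geq m$,
    and is $I$ for $i=d$;
  \item $\tau_{\leq m+1}K(R^{(m)})\simeq F$;
  \item $\sk_mR^{(m+1)}=\sk_mR^{(m)}$.
  \end{itemize}

  Let $Q$ be a quasi-free resolution of $\C$. Then $K(Q)$ is a free resolution
  of $\C$, so $\eta$ is represented by a cocycle $\theta\colon K(Q)_{d+2}\to I$.
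  Adjoining to $Q$ pairs of free generators $v,\partial v$ of degrees $d+1,d$
  adds a contractible summand to $K(Q)$, on which we may define $\theta$ at
  will. So we can assume that $\theta$ is surjective. Lemma~\ref{lem:step} with
  $m=d$ then produces $R^{(d+1)}$.

  Given $R^{(m)}$, write $K=K(R^{(m)})$ and consider the exact sequence
  \[
    0\to H_{m+2}(K)\to\coker(K_{m+3}\to K_{m+2})\to B\to0,
    \qquad B=\partial K_{m+2}.
  \]
  The complex $B\to K_{m+1}\to\cdots\to K_0$ is quasi-isomorphic to $F$, so $B$
  is flat. The bimodule $H_{m+2}(K)$ is finite-valued by
  Lemma~\ref{lem:polynomial}(2). By~\eqref{eq:duality} the sequence splits. Let
  $\theta$ be a retraction onto $H_{m+2}(K)$. Then
  $\tau_{\leq m+2}\fib(\theta)\simeq F$, and Lemma~\ref{lem:step} produces
  $R^{(m+1)}$.

  The union $R=\bigcup_m\sk_mR^{(m)}$ has $K(R)\simeq F$. It is polynomial of
  type $I$ by Lemma~\ref{lem:polynomial}(1).
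\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:lifting}
  Let $R$ and $R'$ be quasi-free and polynomial of types $I$ and $I'$, and
  suppose that $R$ is weakly smooth.
  \begin{enumerate}
  \item There is a morphism $f\colon R\to R'$.
  \item If $\psi\colon I\to I'$ satisfies $\psi\eta_R=0$, then there is a
    morphism $g\colon R\to R'$ with $H_d(g)=H_d(f)+\psi$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $V$ be the generators of $R$ and $K=K(R)$. Define $f$ on $V_0$ by lifting
  along $R'_0\to\C$. For $v\in V_1$ the element $f(\partial v)$ is a boundary,
  so $f$ extends to $\sk_1R$.

  Suppose that $f$ is defined on $\sk_mR$, with $m\geq1$. It extends to
  $\sk_{m+1}R$ if and only if the bimodule map
  \[
    o\colon K_{m+2}\to H_m(R'),\qquad 1\otimes v\otimes1\mapsto[f(\partial v)],
  \]
  vanishes. This map is a cocycle. Indeed, for $w\in V_{m+2}$ write
  $\partial w=\sum a_iv_ib_i+r$ with $v_i\in V_{m+1}$, $a_i,b_i\in R_0$ and
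  $r\in\sk_mR$. Then $\partial^2w=0$ gives
  $\sum f(a_i)f(\partial v_i)f(b_i)=-\partial f(r)$.

  Given a bimodule map $c\colon K_{m+1}\to H_m(R')$, we may alter $f$ on each
  generator $v\in V_m$ by a cycle representing $c(1\otimes v\otimes1)$. For any
  $r\in R_m$, this alters $f(r)$ by a cycle representing $c(\delta r)$. In
  particular it alters $o$ by the coboundary of $c$. Now $H_m(R')$ is zero for
  $m<d$ and is always finite-valued, so $\Hom(K,H_m(R')[m+2])=0$
  by~\eqref{eq:duality}. Thus $f$ extends to $\sk_{m+1}R$ after an alteration on
  $V_m$ alone. This proves (1).

  In (2), the triangle~\eqref{eq:eta} shows that $\psi$ is the restriction to
  $H_{d+1}(K)$ of a cocycle $c\colon K_{d+1}\to I'$. Alter $f$ on $V_d$ by $c$.
  The result still extends to $\sk_{d+1}R$, and hence to $R$ with no further
  change on $\sk_dR$. By Corollary~\ref{cor:hurewicz}, the map on $H_d$ has
  changed by $\psi$.
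\end{proof}

\begin{theorem}\label{thm:uniqueness}
  Let $R$ and $R'$ be weakly smooth and polynomial of types $I$ and $I'$. If
  $I\cong I'$, or if $\C$ has no semisimple block, then $R$ and $R'$ are
  quasi-isomorphic.
\end{theorem}
\begin{proof}
  We may assume that both are quasi-free. Lemma~\ref{lem:lifting} gives
  morphisms in both directions. They induce maps $\varphi\colon I\to I'$ and
  $\varphi'\colon I'\to I$ with $\varphi\eta=\eta'$ and $\varphi'\eta'=\eta$,
  where $\eta=\eta_R$ and $\eta'=\eta_{R'}$. All these data decompose according
  to the blocks, with $I_b=\C_b\otimes_\C I$. The rings $\End(I_b)$ and
  $\End(I'_b)$ are isomorphic to the centre of $\C_b$, so they are local by
  Lemma~\ref{lem:local}.

  Suppose that $\eta_b\neq0$, so that also $\eta'_b\neq0$. The elements
  $1-\varphi_b'\varphi_b$ and $1-\varphi_b\varphi_b'$ annihilate these classes,
  so they are not units. Hence $\varphi_b$ is invertible.

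  Suppose that $\eta_b=0$. Then $I_b[d+1]$ is a direct summand of $K(R)$, so
  $I_b$ and $\C_b$ are flat bimodules. Hence all $\C_b$-modules are flat, and
  $\C_b$ is semisimple. By hypothesis there is then an isomorphism
  $I_b\cong I'_b$. Using Lemma~\ref{lem:lifting}(2), we can replace $\varphi_b$
  by this isomorphism, for all such blocks at once.

  We obtain a morphism $R\to R'$ that is bijective on $H_0$ and on $H_d$. It is
  a quasi-isomorphism because $R$ and $R'$ are polynomial.
\end{proof}

\section{Existence and uniqueness of enhancements}\label{sec:enhancements}

\subsection{Laurent DG categories}

\begin{definition}
  A DG category $\A$ with $H^0(\A)=\C$ is \emph{Laurent} if $H^i(\A)=0$ for
  $i\notin d\ZZ$ and the essential image of $\C$ in $\Dc(\A)$ satisfies
  $\C[d]=\C$.
\end{definition}

In this case $\Dc(\A)$ is Hom-finite, and $\tau^{\leq0}\A$ is polynomial of type
$\C(-,-[-d])$.

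\begin{proposition}\label{prop:laurent}
  Every polynomial DG category $R$ is quasi-isomorphic to $\tau^{\leq0}\A$ for a
  Laurent DG category $\A$, which is unique up to quasi-equivalence.
\end{proposition}
\begin{proof}
  Put $h_y=R(-,y)$. Let $\N\subseteq\Dc(R)$ be the thick subcategory generated
  by the cones of the maps $u_y\colon h_{\sigma y}[d]\to h_y$. Let $\A_R$ be the
  full DG subcategory on the objects $h_y$ of the DG quotient $\Dc(R)/\N$
  \cite{Dri04}.

  Choose objects $y=y_0,y_1,\dots$ with $\sigma y_{n+1}\cong y_n$, and let $L_y$
  be the homotopy colimit of
  \[
    h_{y_0}\to h_{y_1}[-d]\to h_{y_2}[-2d]\to\cdots.
  \]
  The cone of $h_y\to L_y$ lies in the localising subcategory generated by $\N$.
  Since $R$ is polynomial, multiplication by the cycles $u$ on either side gives
  bijections $H_i\to H_{i+d}$ for $i\geq0$. Therefore $L_y$ is right orthogonal
  to $\N$, and $h_y\to L_y$ is bijective on $H_i$ for $i\geq0$. By the
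  localisation theorem \cite{Nee92}, $H_*\A_R(x,y)\cong H_*L_y(x)$. As the maps
  $u_y$ are invertible in the quotient, $\A_R$ is Laurent, and
  $R\to\tau^{\leq0}\A_R$ is a quasi-isomorphism.

  If $\A$ is Laurent and $R=\tau^{\leq0}\A$, then $-\Lo_R\A$ annihilates $\N$.
  So it induces a morphism $\A_R\to\A$ in the homotopy category of DG
  categories. This is bijective on $H^i$ for $i\leq0$, and hence for all $i$
  since $\C[d]=\C$. Finally, $\A_R$ only depends on $R$ up to
  quasi-isomorphism.
\end{proof}

\subsection{Cluster tilting subcategories}

Let $\T$ be a Hom-finite triangulated category with split idempotents and
$\C=\add(\C)\subseteq\T$. Recall that $\C$ is \emph{$d\ZZ$-cluster tilting} if
it is functorially finite, $\C[d]=\C$, and
\[
  \C=\{z\mid\T(\C,z[i])=0,\ 0<i<d\}=\{z\mid\T(z,\C[i])=0,\ 0<i<d\}.
\]
We write $*$ for the operation of taking extensions.

\begin{theorem}[{\cite[Thm.~3.1]{IY08}, \cite[Thm.~5.3]{Bel15},
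    \cite[Sec.~1.3]{JM}}]\label{thm:known}
  Suppose that $\C[d]=\C$ and $\T(\C,\C[i])=0$ for $0<i<d$. The following are
  equivalent:
  \begin{enumerate}
  \item $\C$ is $d\ZZ$-cluster tilting.
  \item $\T=\C*\C[1]*\cdots*\C[d-1]$.
  \item $\C$ generates $\T$ as a thick subcategory, and
    $\C[-1]*\C\subseteq\C*\C[1]*\cdots*\C[d-1]$.
  \end{enumerate}
\end{theorem}

Under the hypotheses of the theorem, suppose that $\C$ is contravariantly
finite. For $z=z_0\in\T$, successive right $\C$-approximations $c_i\to z_i$ give
triangles
\begin{equation}\label{eq:tower}
  z_{i+1}\to c_i\to z_i\to z_{i+1}[1],\qquad 0\leq i<d-1.
\end{equation}
By induction, $\T(\C,z_i[j])=0$ for $0<j\leq i$.

\begin{proposition}\label{prop:ct}
  Let $\A$ be Laurent and $R=\tau^{\leq0}\A$. Then $\C$ is $d\ZZ$-cluster
  tilting in $\T=\Dc(\A)$ if and only if $\C$ has weak kernels and
  $H_i(M\Lo_RN)=0$ for all $i>d+1$, all right $\C$-modules $M$ and all left
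  $\C$-modules $N$.
\end{proposition}
\begin{proof}
  A contravariantly finite subcategory of $\T$ has weak kernels, so we may
  assume that $\C$ has them. The finitely presented $\C$-modules then form an
  abelian category. Hence $H^0(z)=\T(-,z)|_\C$ is finitely presented for every
  $z\in\T$, and $\C$ is contravariantly finite.

  For a DG $R$-module $P$, write $\fd P\leq n$ if $H_i(P\Lo_RN)=0$ for all $i>n$
  and all left $\C$-modules $N$. For $z\in\T$, let $\nu z$ be the DG $R$-module
  $\tau^{\leq0}z$. If $c\in\C$, then $\nu c$ is representable.

  We claim that $\fd\nu y\leq0$ only if $y\in\C$. Indeed, in this case
  $\nu y\Lo_R\C\simeq H^0(y)$ is flat and finitely presented, so it is
  represented by some $c\in\C$. By Nakayama's Lemma, the resulting morphism
  $c\to y$ induces a quasi-isomorphism $\nu c\to\nu y$. It is therefore an
  isomorphism, as $\C[d]=\C$.

  Let $f$ be a morphism in $\C$, and put $z=\fib(f)$ and $M=\coker\C(-,f)$. Form
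  the triangles~\eqref{eq:tower}. We have triangles of DG $R$-modules
  \[
    (\nu z)[1]\to\cone(\nu f)\to M,\qquad
    \nu z_{i+1}\to\nu c_i\to\nu z_i,
  \]
  the latter because $H^0(c_i)\to H^0(z_i)$ is surjective. By dimension
  shifting,
  \[
    \fd M\leq d+1\iff\fd\nu z\leq d-1\iff\fd\nu z_{d-1}\leq0\iff z_{d-1}\in\C.
  \]
  If $\C$ is $d\ZZ$-cluster tilting, then $z_{d-1}\in\C$. So the bound holds for
  all finitely presented $M$, and hence for all $M$. Conversely, the bound
  implies $z\in\C*\cdots*\C[d-1]$ for every $z\in\C[-1]*\C$, and
  Theorem~\ref{thm:known} applies.
\end{proof}

The criterion is related to weak smoothness by the isomorphism
\begin{equation}\label{eq:tor}
  M\Lo_RN\simeq K(R)\Lo_{\C^e}(N\otimes_\kk M).
\end{equation}

\begin{corollary}\label{cor:smooth}
  Let $\A$ be Laurent. If $\tau^{\leq0}\A$ is weakly smooth, then $\C$ is
  locally of finite type and $d\ZZ$-cluster tilting in $\Dc(\A)$. The converse
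  holds if $\kk$ is perfect.
\end{corollary}
\begin{proof}
  Weak smoothness implies twisted periodicity. So the first claim follows from
  Propositions~\ref{prop:periodic-lft} and~\ref{prop:ct} and~\eqref{eq:tor}.
  Conversely, Proposition~\ref{prop:ct} and~\eqref{eq:tor} give
  $H_i(K(R)\Lo_{\C^e}X)=0$ for $i>d+1$ whenever $X=N\otimes_\kk M$. By
  Proposition~\ref{prop:filtration}, the same holds for every finitely presented
  bimodule $X$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
  By Corollary~\ref{cor:smooth}, the DG categories in question are exactly the
  Laurent ones with weakly smooth connective cover. We saw after~\eqref{eq:eta}
  that the map is well defined. It is surjective by
  Theorem~\ref{thm:existence} and Proposition~\ref{prop:laurent}. If $\A$ and
  $\A'$ give equivalent pairs, we may pass to skeleta and assume that
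  $H^0(\A)=H^0(\A')$ and $H^{-d}(\A)\cong H^{-d}(\A')$. Then $\A$ and $\A'$ are
  quasi-equivalent by Theorem~\ref{thm:uniqueness} and
  Proposition~\ref{prop:laurent}.

  If $H^0(\A)$ has an additive generator, we may replace $\A$ by the DG
  endomorphism algebra $A$ of a basic one. The algebra $\Lambda=H^0(A)$ of a
  $d\ZZ$-cluster tilting object is self-injective
  \cite[Thm.~1 and Prop.~2.5]{GKO13}, hence so is $\Lambda^e$. It remains to see
  that $R=\tau^{\leq0}A$ is weakly smooth if and only if it is homologically
  smooth.

  Over $\Lambda^e$, a module of finite flat dimension is projective. So $R$ is
  weakly smooth if and only if $K(R)=R\Lo_{R^e}\Lambda^e$ is perfect. This holds
  if $R$ is perfect over $R^e$. Conversely, let $P$ be a $0$-connective DG
  $R^e$-module such that $P\Lo_{R^e}\Lambda^e$ is a complex of finitely
  generated projective modules in degrees $0,\dots,n$. If $n=0$, then $H_0(P)$
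  lifts to a summand of a finitely generated free $R^e$-module, which maps
  quasi-isomorphically to $P$ by Nakayama's Lemma. If $n>0$, choose a map from a
  finitely generated free module to $P$ that is surjective on $H_0$; its fibre
  satisfies the hypothesis for $n-1$. Hence $P$ is perfect, and we may take
  $P=R$.

  The last assertion follows from Corollary~\ref{cor:smooth}, since a category
  with weak kernels and an additive generator is locally of finite type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  By Corollary~\ref{cor:smooth} and Theorem~\ref{thm:B}, the map from (1) to (3)
  is bijective. Let $(\T,\C)$ be as in (2), let $\B$ be an enhancement of $\T$,
  and let $\A\subseteq\B$ be the full DG subcategory on the objects of $\C$. As
  $\C$ generates $\T$, the DG category $\B$ is quasi-equivalent to that of
  perfect $\A$-modules \cite[Thm.~3.8]{Kel06}. So the map from (1) to (2) is
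  surjective. It follows that the map from (2) to (3) is well defined and that
  both maps are bijective. Moreover, $\A$, and hence $\B$, is determined up to
  quasi-equivalence by the pair $(\C,\C(-,-[-d]))$, which does not depend on the
  enhancement.
\end{proof}

\section{Necessity of the finiteness condition}\label{sec:counter}

\subsection{Proof of Theorem~\ref{thm:C}}

We glue two copies of $\D^{\mathrm{b}}(\operatorname{coh}\mathbb{P}^4)$ along a
bimodule extension that the triangulated structure cannot distinguish from the
split one. Rizzardo, Symons and Van den Bergh \cite{RSVdB26} glue two copies of
a large field in this way. Hochschild classes of degree twice the dimension of a
projective variety were used in \cite{CS12,RVdBN19} to obtain counterexamples on
Fourier--Mukai functors. The comparison of that degree with the length of
injective resolutions is in the spirit of Franke's algebraicity conjecture,
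proved in \cite{PP21}.

\begin{setting}
  Let $X=\mathbb{P}^4_\kk$ and $L=\omega_X^{\otimes2}$. Let $\J$ be a small
  additive category of injective quasi-coherent sheaves that is closed under
  $-\otimes L$ and contains the terms of an injective resolution of length at
  most $4$ of every coherent sheaf. Let $\K$ be the DG category of bounded
  complexes over $\J$.
\end{setting}

Let $\B$ be the DG category whose objects are the complexes $a\in\K$ equipped
with a decomposition of graded sheaves $a=a_0\oplus\cdots\oplus a_4$ such that:
\begin{itemize}
\item the differential is $\partial_1+\partial_2+\cdots$, with
  $\partial_j(a_s)\subseteq a_{s+j}$;
\item $(a,\partial_1)$ is a finite sum of shifted injective resolutions of
  coherent sheaves, and $a_s$ is the sum of their $s$-th terms.
\end{itemize}
The morphism complexes are those of $\K$. Every object of
$\D^{\mathrm{b}}(\operatorname{coh}X)$ has such a model. Indeed, attach the
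resolutions of its cohomology sheaves $H^q$ in increasing order of $q$. The
attaching map sends the $s$-th term for $H^q$ to the $(s+1+q-q')$-th terms for
the $H^{q'}$ with $q'<q$. So $\B$ is the standard enhancement of
$\D^{\mathrm{b}}(\operatorname{coh}X)$.

Let $F^p\subseteq\B(a,b)$ consist of the maps that raise the index $s$ by at
least $p$. The differential $\partial$ of $\B(a,b)$ sends $F^p$ to $F^{p+1}$.
Define a DG subcategory $\cS\subseteq\B$ with the same objects as follows. It
vanishes in positive degrees, $\cS^0$ consists of the cycles in $F^0\B^0$, and
$\cS^{-i}=F^{-i}\B^{-i}$ for $i>0$.

\begin{lemma}\label{lem:decalage}
  The inclusion $\cS\to\B$ is bijective on $H^i$ for $i\leq0$.
\end{lemma}
\begin{proof}
  With respect to $\partial_1$ alone, the cohomology of $\B(a,b)$ in filtration
  degree $p$ is a sum of groups $\Ext^p$ between coherent sheaves, so it
  vanishes for $p<0$. Let $q\leq0$ and $\partial\phi\in F^{q+1}$. If the leading
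  term of $\phi$ has filtration degree $p<q$, then it is a $\partial_1$-cycle,
  and we can remove it by subtracting a boundary. Thus $\phi$ lies in $F^q$
  modulo boundaries. Taking $q=0$ proves surjectivity, and taking $q=i-1$ proves
  injectivity on $H^i$.
\end{proof}

Consider the $\K$-bimodule $N(a,b)=\K(a,b\otimes L)[8]$. The equivalence between
$\D(\B^e)$ and the quasi-coherent derived category of $X\times X$
\cite[Thm.~8.9]{Toe07} sends $\B$ to $\mathcal{O}_\Delta$ and $N$ to
$\Delta_*L[8]=\mathcal{O}_\Delta\otimes\omega_{X\times X}[8]$. Using Serre
duality on $X\times X$, we find that in $\D(\B^e)$
\begin{equation}\label{eq:homs}
  \Hom(\B,\B)=\kk,\qquad\Hom(\B,N)\cong\kk,\qquad\Hom(N[-1],\B)=0.
\end{equation}
Fix a non-zero morphism $\eta\colon\B\to N$.

\begin{lemma}\label{lem:vanishing}
  The composite $\cS\to\B\xrightarrow{\eta}N\to\tau^{\geq-3}N$ is zero in
  $\D(\cS^e)$.
\end{lemma}
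\begin{proof}
  Consider the restriction maps in Hochschild cohomology
  \[
    \HH^*(\J,N)\longleftarrow\HH^*(\K,N)\longrightarrow\HH^*(\B,N).
  \]
  The left one is bijective by Morita invariance. By adjunction, the right one
  is obtained by applying $\HH^*(\K,-)$ to the bimodule map
  \[
    N(a,b)\longrightarrow\RHom_\B(\K(-,a),N(-,b)).
  \]
  This map is a quasi-isomorphism, because the objects of $\B$ are compact
  generators of the quasi-coherent derived category of $X$. So the right
  restriction map is also bijective.

  Thus $\eta$ corresponds to a Hochschild $8$-cocycle $c$ of the ordinary
  category $\J$ with values in $\J(-,-\otimes L)$. Extend $c$ multilinearly to
  matrices. Its extension to complexes is the cocycle
  \[
    \hat c(f_1,\dots,f_j)=\sum\pm\,
    c(\partial,\dots,\partial,f_1,\partial,\dots,\partial,f_j,\partial,\dots,\partial),
  \]
  where the sum runs over all ways of inserting $8-j$ differentials; see
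  \cite[Sec.~3m]{Sei08} or \cite{Low08}. Hence $\hat c$ represents $\eta$.

  Let $f_1,\dots,f_j$ be morphisms in $\cS$ whose degrees add up to $-i$. Then
  $\hat c(f_1,\dots,f_j)$ has degree $-i-j$ in $N$. If $i+j>3$, it vanishes in
  the quotient $\tau^{\geq-3}N$. If $i+j\leq3$, it raises the index $s$ by at
  least $(8-j)-i\geq5$, so it is zero.
\end{proof}

For a DG category $\mathcal{E}$ and a DG bimodule $M$, let $\G(\mathcal{E},M)$
be the gluing of \cite[Sec.~4]{KL15}. Its objects are the triples $(a,b,f)$ with
$f\in Z^0M(a,b)$. The complex of morphisms from $(a,b,f)$ to $(a',b',f')$ is the
fibre of
\begin{equation}\label{eq:gluing}
  \mathcal{E}(a,a')\oplus\mathcal{E}(b,b')\longrightarrow M(a,b'),\qquad
  (\alpha,\beta)\longmapsto\beta f-f'\alpha.
\end{equation}
Put $M_\eta=\fib(\eta)$ and $M_0=\B\oplus N[-1]$, and let
$\G_\eta=\G(\B,M_\eta)$ and $\G_0=\G(\B,M_0)$. These DG categories are
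pre-triangulated, and each has a semiorthogonal decomposition into two copies of
$\D^{\mathrm{b}}(\operatorname{coh}\mathbb{P}^4)$. So each has a full
exceptional collection of length $10$. They are smooth and proper, because $\B$
is and the gluing bimodules are perfect \cite[Sec.~4]{KL15}.
Theorem~\ref{thm:C} follows from the next two propositions.

\begin{proposition}
  $H^0(\G_\eta)$ and $H^0(\G_0)$ are equivalent as triangulated categories.
\end{proposition}
\begin{proof}
  For $\xi\in\{\eta,0\}$ we have morphisms of $\cS$-bimodules
  \[
    M_\xi\longleftarrow\fib(\xi\colon\cS\to N)\longrightarrow
    \fib(\xi\colon\cS\to\tau^{\geq-3}N).
  \]
  By Lemma~\ref{lem:decalage}, both are bijective on $H^i$ for $-2\leq i\leq0$.
  By Lemma~\ref{lem:vanishing}, the right-hand term is independent of $\xi$ up
  to quasi-isomorphism. Apply $\G(\cS,-)$ to the resulting zig-zag of DG
  bimodules, and append the functors $\G(\cS,M_\xi)\to\G_\xi$. This connects
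  $\G_\eta$ to $\G_0$ by DG functors that are essentially surjective on $H^0$.
  By~\eqref{eq:gluing} and the Five Lemma, they are bijective on $H^0$ and
  $H^{-1}$ of the morphism complexes.

  We obtain an equivalence $\Phi\colon H^0(\G_\eta)\to H^0(\G_0)$ and a
  compatible isomorphism $\theta$ between the bimodules $H^{-1}$. They preserve
  triple Massey products of morphisms of degree $0$, since these are cosets in
  $H^{-1}$ that DG functors respect. Now $H^{-1}(x,y)=\Hom(x[1],y)$. By the
  Yoneda Lemma there is a natural isomorphism
  $\alpha_x\colon(\Phi x)[1]\to\Phi(x[1])$ with $\theta(g)=\Phi(g)\alpha_x$.

  By a theorem of Heller \cite[Thm.~13.2]{Hel68}, a sequence
  $x\to y\to z\to x[1]$ is an exact triangle if and only if every representable
  functor $\Hom(w,-)$ sends $x\to y\to z\to x[1]\to y[1]$ to an exact sequence
  and its Toda bracket contains the identity of $x[1]$. Toda brackets agree with
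  Massey products up to a universal sign \cite[Sec.~4.2]{JM}. Both conditions
  are therefore preserved by $(\Phi,\alpha^{-1})$.
\end{proof}

\begin{proposition}
  We have $\dim\HH^1(\G_\eta)<\dim\HH^1(\G_0)$. Hence $\G_\eta$ and $\G_0$ are
  not quasi-equivalent.
\end{proposition}
\begin{proof}
  The gluing $\G(\B,M)$ is Morita equivalent to the triangular matrix category
  with diagonal entries $\B$ and off-diagonal entry $M$. So there is a long
  exact sequence \cite{Kel03}
  \[
    \HH^0(\B)^2\xrightarrow{\rho^0_M}\End(M)\to\HH^1(\G(\B,M))\to
    \HH^1(\B)^2\xrightarrow{\rho^1_M}\Hom(M,M[1]).
  \]
  Here $\rho_M$ is the difference of the left and right actions, and it is
  natural in $M\in\D(\B^e)$. For $M=M_\eta$ or $M_0$, all terms are
  finite-dimensional and $\rho^0_M$ has rank one. Thus
  \[
    \dim\HH^1(\G(\B,M))=\dim\End(M)-1+\dim\ker\rho_M^1.
  \]
  Put $N'=N[-1]$ and consider the triangle $N'\to M_\eta\to\B\to N'[1]$.

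  Suppose that $\rho^1_{M_\eta}(\zeta)=0$. By naturality, $\rho^1_\B(\zeta)$
  factors through a morphism $N'[1]\to\B[1]$, and $\rho^1_{N'}(\zeta)$ factors
  through a morphism $N'\to\B$. Both vanish by~\eqref{eq:homs}. Therefore
  $\ker\rho^1_{M_\eta}\subseteq\ker\rho^1_{M_0}$.

  Since $\eta\neq0$, the map $\Hom(\B,M_\eta)\to\Hom(\B,\B)=\kk$ is zero. Hence
  \begin{align*}
    \dim\End(M_\eta)&\leq\dim\Hom(\B,M_\eta)+\dim\Hom(N',M_\eta)\\
    &\leq\dim\Hom(\B,N')+\dim\End(N')=\dim\End(M_0)-1.\qedhere
  \end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

We enlarge the derived category of the Kronecker algebra by one exceptional
object at a time. Write $\Hom^n(a,b)=\Hom(a,b[n])$. A graded vector space is
\emph{sparse} if it is concentrated in degrees $d\ZZ$. Its \emph{non-sparse
  part} is the sum of its components in the other degrees.

\begin{definition}
  A \emph{stage} $(\T,c,\X)$ consists of:
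  \begin{itemize}
  \item a DG-enhanced triangulated category $\T$ with a full exceptional
    collection, in which all $\Hom^*(a,b)$ have finite total dimension;
  \item a contravariantly finite additive subcategory $\X=\X[d]$ of $\T$;
  \item an object $c\in\X$ such that $\Hom^*(c,t)$ is sparse for all $t\in\X$.
  \end{itemize}
  A stage $(\T',c',\X')$ \emph{extends} it if $\T$ is a full enhanced
  subcategory of $\T'$, the object $c$ is a summand of $c'$, and every $t\in\X$
  has a morphism to some $t'\in\X'$ that is inverted by $\Hom^*(a,-)$ for all
  $a\in\T$.
\end{definition}

Such a category $\T$ has a Serre functor and split idempotents. Extension is a
transitive relation.

\begin{lemma}\label{lem:stage}
  Let $(\T,c,\X)$ be a stage, and let $y\in\T$ be such that $\Hom^*(c,y)$ is
  sparse. There are an extension $(\T',c',\X')$ and a morphism $y\to y'$ with
  $y'\in\add(c')$, whose fibre is an iterated extension of objects $w[j]$ with
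  $j\notin d\ZZ$, $w\in\add(c')$ and $\Hom^*(\T,w)=0$.
\end{lemma}
\begin{proof}
  Adding the objects $y[dn]$ to $\X$, we may assume that $y\in\X$. Say that $y$
  has \emph{level $i$} if $\Hom^n(y,\X)=0$ for $0<n<i$. Level $1$ is automatic.
  If $y$ has level $d$, we simply replace $c$ by $c\oplus y$. So suppose that
  $y$ has level $i<d$. It suffices to find an extension and a morphism
  $y\to y'$, with fibre as in the statement, such that $y'\in\X'$ has level
  $i+1$.

  \emph{Construction.} Let $S$ be the Serre functor of $\T$, and choose a right
  $\X$-approximation $t_0\to\bigoplus_{n=1}^{d-1}Sy[-n]$. Let $\T'$ be obtained
  by gluing to $\T$ an exceptional object $w$ with
  \[
    \RHom(a,w)=0,\qquad\RHom(w,a)=\RHom(a,t_0)^\vee,\qquad a\in\T.
  \]
  For $t\in\X$, let $U_t$ be the non-sparse part of $\Hom^*(w,t)$, and define
  $t'$ by the triangle $U_t\otimes w\to t\to t'$. Then $\Hom^*(w,t')$ is the
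  sparse part of $\Hom^*(w,t)$, and $\Hom^*(a,t')=\Hom^*(a,t)$ for $a\in\T$. Let
  $\X'$ be the additive closure of all $t'$ and all $w[dn]$. As $U_c=0$, it
  contains $c\oplus w$, and $\Hom^*(c\oplus w,s)$ is sparse for all $s\in\X'$.
  We take $c\oplus w$ as the new distinguished object.

  \emph{$\X'$ is contravariantly finite.} Let $z\in\T'$, let $U$ be the
  non-sparse part of $\Hom^*(w,z)$, and let $S'$ be the Serre functor of $\T'$.
  There is a morphism $z\to U\otimes S'w$ that induces the projection onto $U$
  on $\Hom^*(w,-)$. By Serre duality $\Hom(\X',U\otimes S'w)=0$. So we may
  replace $z$ by the fibre of this morphism, and assume that $\Hom^*(w,z)$ is
  sparse.

  As $\T$ is admissible in $\T'$, there is a right $\X$-approximation
  $t_1\to z$. It extends to $t_1'\to z$, because $\Hom(U_{t_1}\otimes w,z)=0$.
  Let $t\in\X$ and $\phi\colon t'\to z$. The restriction of $\phi$ to $t$
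  factors through a morphism $t\to t_1$, which likewise extends to $t'\to t_1'$.
  The difference between $\phi$ and $t'\to t_1'\to z$ factors through
  $U_t\otimes w[1]$, and hence through $\Hom^*(w,z)\otimes w\in\X'$. Therefore
  $t_1'\oplus(\Hom^*(w,z)\otimes w)\to z$ is a right $\X'$-approximation.

  \emph{$y'$ has level $i+1$.} Since $\Hom^{-j}(w,y)=\Hom^j(y,t_0)^\vee$, the
  object $W=U_y\otimes w$ is a sum of objects $w[j]$ with
  $j\equiv i,\dots,d-1\pmod d$. For $s\in\X'$ and $0<n\leq i$, consider the
  exact sequence
  \[
    \Hom^{n-1}(W,s)\to\Hom^n(y',s)\to\Hom^n(y,s)\to\Hom^n(W,s).
  \]
  The first term vanishes, as $\Hom^*(w,s)$ is sparse. We show that the last map
  is injective. If $s$ is a shift of $w$, its source is zero. Let $s=t'$, and
  let $\phi\in\Hom^n(y,t')=\Hom^n(y,t)$ be non-zero. By Serre duality, $\phi$
  has non-zero composite with some morphism $t\to Sy[-n]$, and hence with some
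  morphism $t\to t_0$. So the map $\Hom(t,t_0)\to\Hom^n(y,t_0)$ induced by
  $\phi$ is non-zero. Its dual is composition with $\phi$,
  \[
    U_y^{-n}=\Hom^{-n}(w,y)\longrightarrow\Hom(w,t)=\Hom(w,t').
  \]
  Thus $\phi$ has non-zero image in $\Hom^n(W,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
  Let $\Gamma$ be the Kronecker algebra. We start with
  $\T=\D^{\mathrm{b}}(\operatorname{mod}\Gamma)$, $c=\Gamma$, and the additive
  closure $\X$ of the objects $M[dn]$, for $M$ a finite-dimensional module. This
  is a stage. Indeed, $\Gamma$ is hereditary, and every morphism from a module
  to $M[1]$ factors through the cosyzygy of $M$, so $\X$ is contravariantly
  finite.

  For a stage, put $\C=\add\{c[dn]\mid n\in\ZZ\}$. From any stage that extends
  the initial one, each of the following can be achieved by a further extension.

  (i) \emph{A given module $M$ is isomorphic to $\Hom(\Gamma,y')$ for some
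    $y'\in\C'$.} By the definition of extension, some $y\in\X$ has
  $\Hom(\Gamma,y)\cong M$. Apply Lemma~\ref{lem:stage} to $y$.

  (ii) \emph{A given object $z$ lies in $\C'*\cdots*\C'[d-1]$.} The
  triangles~\eqref{eq:tower} give a morphism $z\to y[d-1]$, with $y=z_{d-1}$,
  whose fibre lies in $\C*\cdots*\C[d-2]$ (to be read as $0$ if $d=1$). As
  $\Hom^*(c,y)$ is sparse, Lemma~\ref{lem:stage} applies to $y$. The fibre of
  the composite $z\to y'[d-1]$ is an iterated extension of objects of
  $\C',\dots,\C'[d-2]$. We have $\Hom(\C'[p],\C'[q+1])=0$ for
  $0\leq p\leq q\leq d-2$, so these can be reordered, and the fibre lies in
  $\C'*\cdots*\C'[d-2]$. This proves (ii).

  Since $\kk$ is countable, each stage has countably many objects up to
  isomorphism. So there is a sequence of stages $(\T_n,c_n,\X_n)$ in which (i)
  is eventually achieved for every $M$, and (ii) for every object of every
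  $\T_n$. Put $\T=\bigcup\T_n$ and $\C=\bigcup\C_n$. Then $\T$ is algebraic and
  Hom-finite with split idempotents, and $\C$ is $d\ZZ$-cluster tilting by
  Theorem~\ref{thm:known}.

  Every finite-dimensional $\Gamma$-module is of the form $\C(\Gamma,y)$, and
  $\Gamma$ has infinite representation type. By Lemma~\ref{lem:finite-add},
  $\C^\op$ is not locally of finite type. The theorem follows from
  Proposition~\ref{prop:periodic-lft}.
\end{proof}

\section{Recognition theorems}\label{sec:recognition}

\begin{setting}
  The field $\kk$ is perfect. Triangulated categories are Hom-finite and
  algebraic, with split idempotents.
\end{setting}

\begin{theorem}\label{thm:recognition}
  Let $\C\subseteq\T$ and $\C'\subseteq\T'$ be $d\ZZ$-cluster tilting
  subcategories. Suppose that $\C$ is locally of finite type and has no
  semisimple block. If $\C\simeq\C'$ as $\kk$-linear categories, then any
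  enhancements of $\T$ and $\T'$ are quasi-equivalent. In particular,
  $\T\simeq\T'$ as triangulated categories.
\end{theorem}
\begin{proof}
  Identify skeleta of $\C$ and $\C'$, and let $\A$ and $\A'$ be the
  corresponding full DG subcategories of the enhancements. Their connective
  covers are weakly smooth by Corollary~\ref{cor:smooth}, so they are
  quasi-isomorphic by Theorem~\ref{thm:uniqueness}. By
  Proposition~\ref{prop:laurent}, $\A$ and $\A'$ are quasi-equivalent, and hence
  so are their DG categories of perfect modules.
\end{proof}

\begin{example}
  Let $\C\subseteq\T$ be $d\ZZ$-cluster tilting, and suppose that each functor
  $\C(-,x)$ vanishes on all but finitely many indecomposable objects. Taking
  $x'$ to be the sum of the remaining ones shows that $\C$ is locally of finite
  type. So $\T$ has a unique enhancement. For $d=1$ this covers all locally
  finite triangulated categories. By Theorem~\ref{thm:recognition}, those
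  without semisimple blocks are determined by their underlying additive
  categories.
\end{example}

\begin{example}
  Let $\T$ be a cluster tube, that is, the orbit category under $\tau^{-1}[1]$
  of the bounded derived category of nilpotent representations of an oriented
  cycle \cite{Kel05}. Its indecomposable objects are those of the tube, and it
  is not locally finite. The cycle defines a natural endomorphism $t$ of the
  identity functor that commutes with $\tau$ and $[1]$, and so descends to $\T$.
  Each object $x$ is annihilated by some power $t^n$. Then $t^{2n}$ annihilates
  the fibre of every morphism in $\add(x)$, and it annihilates only finitely
  many indecomposable objects. Thus $\T$ is locally of finite type. It has a
  unique enhancement and is determined by its underlying additive category.
\end{example}

\end{document}
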